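\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\kb}{{\bar k}}
\newcommand{\Eu}{\mathrm{Eu}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\title[Pencils of del Pezzo surfaces of degree $4$]{On rationality of del Pezzo fibrations of degree $4$ with singularities and over non-closed fields}
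\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all rational complex Mori fibrations in del Pezzo surfaces of degree $4$, with no assumption on the singularities. Their generic fibers belong to five explicit families. The same list contains all rational fibrations with a section over any field of characteristic zero. For the proof we extend the irrationality statement of Shokurov's conjecture on conic bundles to such fields. We also give a complete rationality criterion over these fields for standard fibrations, with or without a section.
\end{abstract}

\maketitle

\section{Introduction}

Degree $4$ is the largest degree in which a complex del Pezzo fibration over $\PP^1$ can be irrational. For nonsingular fibrations the basic result is the following.

\begin{theorem*}[Alexeev \cite{Al}]
Let $X\to\PP^1$ be a standard complex del Pezzo fibration of degree $4$, with topological Euler characteristic $\chi(X)$. Then $X$ is rational if and only if either $\chi(X)\in\{0,-8\}$, or $\chi(X)=-4$ and the intermediate Jacobian of $X$ is the Jacobian of a curve.
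\end{theorem*}

Shramov \cite{Sh} showed that the fibrations with $\chi(X)=-4$ form two families, and stated that all of them are rational. The last statement needs a correction: the members of the second family are birational to \emph{nonsingular} cubic threefolds (see Remark~\ref{rem:cubic}). Cubic threefolds already appear in the description of general fibrations of small height in \cite{HT1,HKT}; see also \cite{HT2}.

Our goal is to extend the criterion to singular fibrations and to non-closed fields. Let $S$ be a del Pezzo surface of degree $4$ over $k(t)$. Put $\chi(S)=16-\delta$, where $\delta$ is the least degree of the discriminant of a pair of equations of $S$ over $\PP^1$ (see Section~\ref{sec:setup}). If $S$ is the generic fiber of a standard fibration $X$, then $\chi(S)=\chi(X)$.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero. Let $X\to\PP^1$ be a threefold over $k$, with arbitrary singularities, whose generic fiber $S$ is a del Pezzo surface of degree $4$ and Picard rank $1$ over $k(t)$.
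\begin{enumerate}
\item If $S$ has a $k(t)$-point and $X$ is rational over $k$, then $\chi(S)\in\{0,-4,-8\}$.
\item Let $k$ be algebraically closed. Then $X$ is rational if and only if $\chi(S)\in\{0,-4,-8\}$ and $X$ is not birational to a nonsingular cubic threefold. The second condition is needed only for $\chi(S)=-4$.
\end{enumerate}
\end{theorem}

Part (2) applies to every Mori fibration of degree $4$ over $\PP^1$. In part (1) the Picard rank may grow over $\kb(t)$, and $X$ may be geometrically rational. Part (1) is false without the $k(t)$-point (Example~\ref{ex}). For standard fibrations no point is needed and the answer is complete. The types $T_i$ are defined in Section~\ref{sec:setup}.

\begin{theorem}\label{thm:standard}
A standard del Pezzo fibration $X\to\PP^1$ of degree $4$ over a field $k$ of characteristic zero is rational over $k$ if and only if one of the following holds.
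\begin{enumerate}
\item $\chi(X)=-8$.
\item $\chi(X)=-4$, $X$ is a blowup of a quadric (type $T_1$), and $X(k)\ne\varnothing$.
\item $\chi(X)=0$, $X$ is a blowup of an intersection of two quadrics in $\PP^5$ (type $T_3$), and this intersection contains a line defined over $k$.
\item $\chi(X)=0$, $X$ is of type $T_4$, and the associated quadric surface bundle \eqref{eq:W} has a section over $k$.
\end{enumerate}
\end{theorem}

As in \cite{Al}, we pass to a conic bundle. Shokurov's conjecture on the rationality of complex conic bundles (see \cite{Pr}, and \cite{PS} for tetragonal ones) was recently proved by Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ}. Theorem~\ref{thm:main}(2) follows from their theorem and our construction of minimal models. For part (1) we extend their theorem to non-closed fields (Theorem~\ref{thm:conic}). We follow their method, which uses quantum cohomology. The new difficulty is that the discriminant may contain isolated $(-2)$-curves, which prevent the reduction to the case where $2K+\Delta$ is nef. Theorem~\ref{thm:standard} also uses the torsor obstruction of \cite{HT3,BW}.

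\section{Definitions, notation and statements of the results}\label{sec:setup}

The field $k$ has characteristic zero. Rationality and the Picard rank $\rho$ refer to the field of definition. Del Pezzo surfaces are nonsingular.

\begin{definition}
A del Pezzo fibration $X\to\PP^1$ is \emph{standard} if $X$ is nonsingular and projective, the fibers are normal, and $\rho(X_\kb)=2$.
\end{definition}

A \emph{model} of a del Pezzo surface $S$ of degree $4$ over $k(t)$ is a pair of quadratic forms $f_1,f_2$ in $x_1,\dots,x_5$ defining $S$, such that the coefficient of $x_ix_j$ in $f_l$ is a form of degree $d_i+d_j+b_l$ in $t_0,t_1$. Here $d_1\ge\dots\ge d_5=0$ and $b_1\le b_2$ are integers. Thus a model is an intersection of two fiberwise quadrics in the scroll $\FF(d_1,\dots,d_5)$. Put
\[
n=b_2-b_1,\qquad e_i=2d_i+b_1,\qquad e=\sum e_i,\qquad \chi=16-8e-20n.
\]
The coefficients of the binary quintic $\det(\lambda f_1+\mu f_2)$ have degrees $e,e+n,\dots,e+5n$. Its discriminant is a nonzero form of degree $16-\chi$. Let $\chi(S)$ be the largest value of $\chi$ over all models of $S$, and call a model \emph{minimal} if it attains this value.

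A standard fibration $X$ of degree $4$ is a model of its generic fiber, and $\chi$ is its Euler characteristic \cite[Section~2 and proof of Corollary~5.1]{Sh}.

We single out five types of models. The first two are the families $X_1$ and $X_2$ of \cite{Sh}.
\[
\begin{array}{c|c|c|c|r}
 &(d_1,\dots,d_5)&(b_1,b_2)&(e_1,\dots,e_5)&\chi\\ \hline
T_1&(0,0,0,0,0)&(0,1)&(0,0,0,0,0)&-4\\
T_2&(2,1,1,1,0)&(-2,-1)&(2,0,0,0,-2)&-4\\
T_3&(1,0,0,0,0)&(0,0)&(2,0,0,0,0)&0\\
T_4&(2,2,1,1,0)&(-2,-2)&(2,2,0,0,-2)&0\\
T_5&(1,1,1,1,0)&(-1,-1)&(1,1,1,1,-1)&-8
\end{array}
\]
The precise form of Theorem~\ref{thm:main}(1) is as follows.

\begin{theorem}\label{thm:list}
Under the assumptions of Theorem~\ref{thm:main}(1), every minimal model of $S$ is of one of the types $T_1,\dots,T_5$.
\end{theorem}

\begin{remark}
Over a non-closed field we do not decide which \emph{singular} members of these families are rational. For $T_2$ this is a question about singular cubic threefolds.
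\end{remark}

Let $Z$ be a nonsingular projective surface over $k$, and let $\alpha\in\mathrm{Br}(k(Z))[2]$. The \emph{ramification curve} $\Delta=\Delta_Z$ is the sum of the curves along which $\alpha$ has a nontrivial residue. The residues define a double cover of $\Delta$. They are taken over $k$, so this cover may split over $\kb$. A curve is \emph{nodal} if it has at most ordinary double points.

\begin{theorem}\label{thm:conic}
Let $Z$ be geometrically rational, and let $\alpha$ be the class of a conic over $k(Z)$. If $\Delta$ is nodal and $|2K_Z+\Delta|\ne\varnothing$, then the function field of the conic is not purely transcendental over $k$.
\end{theorem}

For $k=\CC$ this is \cite[Theorem~A]{CKPZ}. We prove it in Section~\ref{sec:proof}, and deduce the other theorems in Sections~\ref{sec:appl} and~\ref{sec:standard}.

\section{Preliminaries}

\subsection{Conic bundles}
Fix a conic over $k(Z)$ with class $\alpha$. Curves and points of $Z$ are taken over $\kb$ unless stated otherwise. The first lemma is a variant of the construction of standard models, cf.~\cite{Av}.

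\begin{lemma}\label{lem:model}
The conic is the generic fiber of a fibration $\pi\colon Y\to Z$ given by a quadratic form on a rank $3$ bundle, with values in a line bundle and with discriminant $\Delta$. The threefold $Y$ is nonsingular over $Z\setminus\mathrm{Sing}\,\Delta$. At a node of $\Delta$ one of the following holds.
\begin{enumerate}
\item[(a)] The cover of $\Delta$ is unbranched, and $\alpha$ is unramified along the exceptional curve of the blowup of the node.
\item[(b)] The cover is branched on both branches, and $Y$ is nonsingular over the node.
\end{enumerate}
\end{lemma}

\begin{proof}
At a prime divisor with uniformizer $\varpi$, the ternary form is similar to a unimodular form or to $\langle a,b,\varpi c\rangle$ with units $a,b,c$. In the second case the residue is $-ab$. If it is trivial, the form is isotropic over the completion, and so is again similar to a unimodular one. These local lattices and scalings define a form on a reflexive sheaf, which is locally free since $Z$ is a nonsingular surface. Its discriminant is $\Delta$.

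At a point of corank $1$ the form is $\langle a,b,\delta\rangle$, where $\delta$ is an equation of $\Delta$. This gives the claim at nonsingular points of $\Delta$, and gives (a) at a node.

Otherwise the corank at a node is $2$, and the form is $\langle a\rangle\perp\psi$, where $\psi$ vanishes at the node. The linear part of $\psi$ is a pencil of binary forms with two distinct singular members. In suitable coordinates it is $xu^2+yv^2$, where $x,y$ are local parameters on $Z$. This gives (b).
\end{proof}

Call a node \emph{essential} if $\alpha$ is ramified along its exceptional curve. Such a node satisfies (b). Call a $(-2)$-curve \emph{special} if it is a connected component of $\Delta$. A special curve has degree $-2$ with respect to $2K_Z+\Delta$.

\begin{lemma}\label{lem:parity}
Let a nonsingular rational curve $C$ be a connected component of $\Delta$. Then $\pi^{-1}(C)$ consists of two ruled surfaces $P_1,P_2$ meeting along a section $\gamma$, whose self-intersection on each of them is $C^2/2$. In particular, $C^2$ is even.
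\end{lemma}

\begin{proof}
The cover of $C$ is \'etale, so it splits over $\kb$. This gives $P_1$ and $P_2$. The residue is nontrivial, so the Galois group interchanges them. The two self-intersections $P_2\cdot\gamma$ and $P_1\cdot\gamma$ are therefore equal, and their sum is $C^2$.
\end{proof}

\begin{lemma}\label{lem:curves}
Let $\Sigma$ be a Galois invariant sum of distinct special curves, and put $N=2K_Z+\Delta-\Sigma$. Then $N$ has degree zero on the components of $\Sigma$. Let $E$ be an irreducible curve with $E^2<0$.
\begin{enumerate}
\item If $E$ is neither special nor a $(-1)$-curve, then $N\cdot E\ge0$.
\item Let $E$ be a $(-1)$-curve. Assume that no nonzero effective nef divisor with connected support consists of conjugates of $E$ and components of $\Sigma$. Then the conjugates of $E$ are disjoint, $E\cdot\Sigma\le1$, and no component of $\Sigma$ meets two conjugates of $E$. Hence these conjugates, together with the components of $\Sigma$ meeting them, can be contracted over $k$ to a nonsingular surface.
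\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear. In (1), if $E\not\subset\Delta$, then $N\cdot E\ge2K_Z\cdot E\ge0$. If $E\subset\Delta$, put $s=(\Delta-E)\cdot E$. Then
\[
N\cdot E=4p_a(E)-4-E^2+s.
\]
Under our assumptions this is negative only if $p_a(E)=0$ and $(E^2,s)$ is $(-3,0)$ or $(-2,1)$. Lemma~\ref{lem:parity} excludes the first case. In the second case the node on $E$ satisfies (a), since a double cover cannot have exactly one branch point. Blowing up this node and its conjugates leads to the first case.

If a conclusion of (2) fails, then a divisor of one of the forms $E+E'$, $E+C$, $C+2E+C'$, $E+C+E'$ is nef. Here $E'$ is conjugate to $E$, and $C,C'\subset\Sigma$.
\end{proof}

\subsection{Quantum cohomology}
Let $k\subset\CC$. Let $Y$ be a closed point, a nonsingular projective curve, or a nonsingular projective geometrically rationally connected threefold over $k$. The even cohomology of $Y_\CC$ is spanned by algebraic classes, so the Galois group acts on it. Let $H(Y)$ be the complex vector space of invariant even classes. Gromov--Witten invariants are Galois invariant, so the big quantum product $\star$ with parameter in $H(Y)$ preserves $H(Y)$.

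Choose a homogeneous basis $\phi_a$ of $H(Y)$, and let $|\phi_a|$ be the complex degree. The structure constants of $\star$ are series in variables $\tau_a$, for $|\phi_a|\ne1$, and in Novikov monomials. We identify the monomials of curve classes that have the same degree on all divisors defined over $k$. The Euler field is
\[
\Eu=-K_Y+\sum(1-|\phi_a|)\tau_a\phi_a.
\]
Let $m(Y)$ be the multiset of the algebraic multiplicities of the eigenvalues of $\Eu\star$ on $H(Y)$, over an algebraically closed field containing these series.

\begin{theorem}[Iritani \cite{Ir}; see \cite{KKPY} for non-closed fields]\label{thm:blowup}
Let $Y$ be a threefold as above, and let $\widetilde Y$ be its blowup along a nonsingular $k$-irreducible center $C$ of codimension $r$. Then $m(\widetilde Y)$ is the union of $m(Y)$ and $r-1$ copies of $m(C)$.
\end{theorem}

Iritani's theorem gives a formal isomorphism, preserving products and Euler fields, between the quantum cohomology of $\widetilde Y_\CC$ and the product of those of $Y_\CC$ and of $r-1$ copies of $C_\CC$. The isomorphism is determined by Gromov--Witten invariants, Chern classes, pull-backs and push-forwards. So it commutes with the Galois action and restricts to the invariant parts. Eigenvalues of different factors are distinct, since they can be shifted independently along the units. This is the form stated above.

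For $k=\CC$ the first part of the next statement is due to Cai \cite{Cai}.

\begin{corollary}\label{cor:obstruction}
If a threefold $Y$ is rational over $k$, then all elements of $m(Y)$ are at most $2$. If moreover $b_3(Y)=0$, they are all equal to $1$.
\end{corollary}

\begin{proof}
Use weak factorization over $k$ \cite{AKMW}. For $\PP^3$, for points and for curves with rational components all multiplicities are $1$. For any other $k$-irreducible curve $m(C)=\{2\}$. This proves the first claim.

Blowing up a curve of the last kind adds exactly one $k$-indecomposable factor to the intermediate Jacobian, which is a principally polarized abelian variety over $k$ \cite{BW}. The other blowups do not change it. The decomposition into such factors is unique, so their number equals the number of elements $2$ in $m(Y)$.
\end{proof}

Each $\phi\in H(Y)$ defines a derivation $\partial_\phi$. It is $\partial/\partial\tau_a$ for $\phi=\phi_a$ with $|\phi_a|\neq1$. For a divisor $\phi$, it multiplies the monomial of a curve class $\beta$ by $\phi\cdot\beta$. We extend $\phi\mapsto\partial_\phi$ linearly over the coefficients. Let $G$ be the grading operator. Potentiality and the dimension axiom give the usual identity
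\begin{equation}\label{eq:flat}
\partial_\phi(\Eu\star)=(\phi\star)+[\phi\star,G].
\end{equation}

\begin{lemma}\label{lem:nonsplit}
Let $R=\prod_{d\ge0}R_d$ be a complete graded domain containing the $\CC$-algebra generated by the structure constants and the $\tau_a$. Suppose that the derivations $\partial_{\phi_a}$ extend to $R$, acting on each $R_d$ separately. Suppose that the quotient algebra $H(Y)\otimes R_0$ has an idempotent $\epsilon_0$ of rank $s$ and an element $v$ such that $\epsilon_0\star v$ is nilpotent and
\[
\epsilon_0\star\Eu=\epsilon_0\star(u_0+v),\qquad u_0\in R_0.
\]
If $\partial_v-j$ is injective on every $R_d$ for every integer $j>0$, then $m(Y)$ has an element that is at least $s$.
\end{lemma}

\begin{proof}
Lift $\epsilon_0$ to an idempotent $\epsilon$ of $H(Y)\otimes R$. Write $\tr$ for the trace of multiplication, and put
\[
u=\tfrac1s\tr(\epsilon\star\Eu),\qquad \nu=\epsilon\star(\Eu-u),\qquad a_j=\tr(\nu^j).
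\]
The derivative of the projector $\epsilon\star$ is off-diagonal, so it does not contribute to the derivatives of these traces. Neither does the commutator in \eqref{eq:flat}, since $\star$ is commutative. Hence
\[
\partial_\phi u=\tfrac1s\tr(\epsilon\star\phi),\qquad
\partial_\phi a_j=j\tr\bigl(\epsilon\star\nu^{j-1}\star(\phi-\partial_\phi u)\bigr).
\]
Take $\phi=\nu+(1-\epsilon)\star v$. Then $\partial_\phi u=0$ and $\partial_\phi a_j=ja_j$. Also $\phi\equiv v$ modulo positive degrees. So the lowest homogeneous term of $a_j$ is killed by $\partial_v-j$. Thus $a_j=0$ for all $j>0$, and $\nu$ is nilpotent.
\end{proof}

\section{Proof of Theorem~\ref{thm:conic}}\label{sec:proof}

The data, and a rational parametrization if there is one, descend to a finitely generated field. So we may assume that $k\subset\CC$.

\subsection{Choice of the surface}
Blow up the nodes that are not essential. This replaces $2K_Z+\Delta$ by its pull-back, and now all nodes are essential. Let $\Sigma$ be the sum of all special curves. They are fixed components of $|2K_Z+\Delta|$, so $N=2K_Z+\Delta-\Sigma$ is effective.

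Suppose that $N\cdot E<0$ for an irreducible curve $E$. Then $E^2<0$, and $E$ is a $(-1)$-curve by Lemma~\ref{lem:curves}(1). Thus $(\Delta-\Sigma)\cdot E\le1$. Since $N$ is effective, Lemma~\ref{lem:curves}(2) applies, and we perform the contraction described there.

If $E\not\subset\Delta$, the image of $\Delta$ is nonsingular or empty near the image of $E$. If $E\subset\Delta$, then $E$ misses $\Sigma$ and meets $\Delta-E$ transversally in at most two points. So we get at worst an essential node. In both cases $2K_Z+\Delta$ stays effective.

Repeating this step, we may assume that $\Delta$ is nodal, all nodes are essential, and $N$ is nef. The threefold $Y$ of Lemma~\ref{lem:model} is then nonsingular.

Let $C_1,\dots,C_r$ be the $k$-irreducible components of $\Sigma$. Let $Z\to Z'$ be the contraction of $\Sigma$, and let $A$ be the pull-back of an ample Cartier divisor on $Z'$. Let $H(Z)$ be the invariant cohomology of $Z$, and let $p$ be the class of a point. Let $\mathfrak m\subset H(Z)$ be spanned by $p$ and by the divisors orthogonal to all $C_i$. Put $H'=\CC\oplus\mathfrak m$. This is an algebra of dimension at least $3$, with socle $\CC p$. By Corollary~\ref{cor:obstruction}, it suffices to apply Lemma~\ref{lem:nonsplit} with $s=\dim H'$.

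Put $h=-K_Y$, and omit $\pi^*$ from the notation. Preimages of $k$-irreducible curves are $k$-irreducible, so $\rho(Y)=\rho(Z)+1$. By Poincar\'e duality,
\[
H(Y)=H(Z)\oplus hH(Z).
\]

\subsection{Coefficients}
Take $p$ as a basis element of $H(Y)$. Denote its variable by $w$, and the other variables $\tau_a$ by $\tau'$. Write the monomial of a curve class $\beta$ as
\[
q^{h\cdot\beta}Q_1^{n_1}\cdots Q_r^{n_r}Q^b,
\]
where $n_i=-\frac12C_i\cdot\beta$ and $b$ is the linear function defined by $\beta$ on the divisors in $H'$. Put
\[
O=\CC(q)[[Q_1^{1/2},\dots,Q_r^{1/2},\tau']],\qquad
\Omega=\operatorname{Frac}O,\qquad
R_d=\bigoplus_{A\cdot b=d}\Omega[w]\,Q^b.
\]
The sum is over the finitely many $b$ of degree $d$ that come from effective classes.

The structure constants lie in $R=\prod R_d$. Indeed, the exponent of $q$ is determined by the dimension axiom. For fixed $b$ the $n_i$ are bounded below, since $lA-C_i$ is nef for large $l$. Finally, a curve of degree $d$ on $Z'$ passes through a bounded number of general points. This bounds the number of insertions of $p$, that is, the degree in $w$.

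In the next two subsections $\star$ denotes the product modulo $\prod_{d>0}R_d$, which counts the curves contracted in $Z'$. By the divisor axiom and associativity, $H'$ acts by cup product. Hence $\partial_p(\phi\star)=\partial_\phi(p\star)=0$, and the product is defined over $O$. A connected contracted curve meets the preimage of at most one $C_i$. Therefore
\begin{equation}\label{eq:orth}
\mathfrak m\star C_i=0,\qquad C_i\star C_j=0\quad(i\ne j).
\end{equation}

\subsection{Curves in the fibers}
This step is as in \cite[Section~3]{CKPZ}. At the closed point of $O$ only curves in the fibers of $\pi$ contribute, and $H(Z)$ acts by cup product. The components of the degenerate fibers are generically unobstructed and sweep out $\pi^*\Delta$. One fiber passes through a general point. Also $\pi_*h^2=-4K_Z-\Delta$, see \cite[Section~3]{Pr}. Hence for some number $c$ we have
\begin{equation}\label{eq:hh}
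h\star h=-\bigl(2K_Z+\tfrac12\Delta\bigr)h+cp+q\Delta+4q^2.
\end{equation}
This equation for $h$ has two roots in $H(Z)\otimes\CC(q)$. Modulo $p$ they are
\[
h_+=2q-K_Z,\qquad h_-=-2q-\tfrac12(2K_Z+\Delta).
\]
So at the closed point the algebra is a product of two copies of $H(Z)\otimes\CC(q)$.

Lift the idempotent of $h_-$ to an idempotent $\epsilon_-$ over $O$, and let $B$ be the corresponding factor of $H(Y)\otimes O$. By Nakayama's lemma, $\epsilon_-\star$ is an isomorphism of $H'\otimes O$-modules $H(Z)\otimes O\to B$. Thus
\begin{equation}\label{eq:Eu}
\epsilon_-\star\Eu=\epsilon_-\star\Bigl(u_0+D'+\sum a_iC_i+(a-w)p\Bigr),
\end{equation}
where $u_0,a_i,a\in O$ and $D'$ is a divisor class in $H'\otimes O$. At the closed point of $O$ we have $D'=-\frac12N$.

\subsection{Special curves}
We claim that $c_i=\epsilon_-\star C_i$ is not nilpotent.

Consider the stable maps of degree one over a geometric component of $C_i$. By Lemma~\ref{lem:parity}, the preimage of this component is $P_1\cup P_2$, where $P_j\cong\FF_1$ and $\gamma=P_1\cap P_2$ is the negative section of both surfaces. The normal bundle of $\gamma$ is $\OO(-1)^2$. The normal bundle $\mathcal N_j$ of $P_j$ is $\OO(-\gamma-2\ell)$, where $\ell$ is a ruling. We sort the maps by their degree with respect to $h$.

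The only map of degree $0$ is $\gamma$, and it counts with multiplicity $1$.

The maps of degree $1$ form the two planes $|\gamma+\ell|$ on $P_1$ and $P_2$. On each of these curves $\mathcal N_j$ has $h^0=0$ and $h^1=1$. So the planes are reduced, and the groups $H^1$ form the obstruction line bundle. Since $\chi(P_j,\mathcal N_j)=0$, the Leray spectral sequence shows that this line bundle has Euler characteristic $0$, hence degree $-1$, on the pencil of curves through a general point of $P_j$. The virtual cycle swept out by these maps is therefore $-P_1-P_2$.

The maps of degree $2$ do not contribute to $C_i\star C_i$, since they miss a general point of $Y$. Higher degrees are excluded by the dimension axiom.

The sum of the curves $\gamma$ over all components of $C_i$ equals $\frac12hC_i$ modulo $p$, as one sees by applying $\pi_*$. So at $\tau'=0$ the divisor axiom gives
\[
C_i\star C_i\equiv4Q_i\bigl(\tfrac12hC_i-qC_i\bigr)\pmod{p,\ Q_i^2}.
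\]
The $O$-algebra $B/\mathfrak mB$ has the basis $\epsilon_-,c_1,\dots,c_r$. Using \eqref{eq:orth} and the value of $h_-$, we find that the trace of $c_i$ on it at $\tau'=0$ is $-8qQ_i$ plus terms of higher order. This proves the claim.

Write $B\otimes\Omega=B'\times B''$, where $\sum c_i$ is nilpotent on $B'$ and invertible on $B''$. By the claim and \eqref{eq:orth}, we have $\dim B''\ge r$ and $\mathfrak mB''=0$. Hence $\dim B'\le\dim H'$, and the image of $p$ in $B'$ is nonzero. Since $p$ spans the socle, $H'\otimes\Omega\to B'$ is an isomorphism. Let $\epsilon_0$ be the unit of $B'$. The element $\epsilon_0\star C_i$ is killed by $\mathfrak m$, so it is a multiple of $\epsilon_0\star p$.

\subsection{End of the proof}
Now \eqref{eq:Eu} gives $\epsilon_0\star\Eu=\epsilon_0\star(u_0+v)$ with $v=D'+(a'-w)p$ and $a'\in\Omega$. For $f\in\Omega[w]$ we have
\[
\partial_v(fQ^b)=\Bigl((D'\cdot b)f+(a'-w)\frac{df}{dw}\Bigr)Q^b.
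\]
Suppose that this equals $jfQ^b$ with $j>0$ and $f\neq0$. The leading coefficient in $w$ gives the equality $D'\cdot b=j+\deg f$ in $O$. At the closed point it yields $-\frac12N\cdot b>0$, which is impossible since $N$ is nef. So Lemma~\ref{lem:nonsplit} applies, and $Y$ is irrational. \qed

\section{Application to del Pezzo fibrations of degree $4$}\label{sec:appl}

\subsection{Minimal models}
Let $S$ be a del Pezzo surface of degree $4$ over $k(t)$, with $\rho(S)=1$ and with a $k(t)$-point. If $k=\kb$, the point exists by the Tsen--Lang theorem.

Let $L=k(t,\lambda)$ be the function field of the pencil of quadrics through $S$. The lines through the given point on the generic quadric form a conic over $L$. Its function field is $k(X)$. Indeed, a general point of $S$ is joined to the given point by a line that lies on a unique quadric of the pencil, and this line determines the point.

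The class $\alpha$ of the conic is that of the even Clifford algebra of the generic quadric. Suppose that at a discrete valuation of $L$ the quadric is $f'\perp\varpi f''$, with $f'$ and $f''$ unimodular. Then the residue of $\alpha$ is the signed discriminant of the reduction of whichever of $f',f''$ has even rank.

Consider nonsingular projective surfaces $Z$ with function field $L$ such that $g=t\colon Z\to\PP^1$ is a morphism. Let $F$ be a fiber of $g$. The five singular quadrics give five pairs of pencils of conics on $S$. The differences of their classes form, together with $K_S$, a basis of the geometric Picard group over $\mathbb Q$. So $\rho(S)=1$ means exactly that the residues at the singular quadrics are nontrivial, that is,
\[
\Delta_Z\cdot F=5,\qquad (2K_Z+\Delta_Z)\cdot F=1.
\]

Regard the rank $2$ bundle $\GG_Z=g_*\OO(2K_Z+\Delta_Z)$ as a sheaf of rational bicanonical forms. For a birational morphism $\widetilde Z\to Z$ we have $\GG_{\widetilde Z}\subset\GG_Z$. Equality holds if $\Delta_Z$ is nodal, since its proper transforms have multiplicity at most $2$ everywhere. Hence all surfaces with nodal $\Delta_Z$ give the same sheaf $\GG$, and $\GG\subset\GG_Z$ for every $Z$.

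A model of $S$ gives the surface $Z=\FF_n$ and the spectral curve $D=\{\det(\lambda f_1+\mu f_2)=0\}$, cf.~\cite{HKT}. We have $D\ge\Delta_Z$, and the difference consists of fibers. Let $\sigma=\{\mu=0\}$, so that $\sigma^2=-n$ and $D\cdot\sigma=e$. Then
\begin{equation}\label{eq:adj}
2K_Z+D\sim\sigma+(e+3n-4)F,\qquad \deg g_*\OO(2K_Z+D)=-4-\chi/4.
\end{equation}

\begin{proposition}\label{prop:min}
A model is minimal if and only if $D=\Delta_Z$ and $\GG_Z=\GG$. In particular, $\chi(S)=-16-4\deg\GG$.
\end{proposition}

\begin{proof}
We have $\GG\subset\GG_Z\subset g_*\OO(2K_Z+D)$, and the second inclusion is strict unless $D=\Delta_Z$. By \eqref{eq:adj}, it suffices to construct one model for which both inclusions are equalities.

\emph{Step 1: the surface.} Choose $Z$ with $\GG_Z=\GG$ and with least Picard rank. Suppose that $g$ has a reducible geometric fiber. Let $\Sigma$ be the sum of the special curves contained in fibers, and put $N=2K_Z+\Delta_Z-\Sigma$. Then $g_*\OO(N)=\GG$ and $N\cdot F=1$.

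Since $K_Z\cdot F=-2$, the $(-1)$-curves of the reducible fiber have total multiplicity at least $2$. By Lemma~\ref{lem:curves}(1), one of them satisfies $N\cdot E\le0$. An effective nef divisor supported in a fiber is proportional to that fiber. So Lemma~\ref{lem:curves}(2) gives a contraction $\varphi\colon Z\to Z_1$ over $\PP^1$.

The degree of $N$ on each contracted curve is nonpositive. By the negativity lemma, $N-\varphi^*\varphi_*N$ is effective. Hence $N$ and $\varphi_*N$ have the same direct image on $\PP^1$. The remaining components of $\Sigma$ are still special on $Z_1$, so $\GG_{Z_1}=\GG$. This contradicts the choice of $Z$.

Thus $g$ is smooth. It has a divisor of relative degree $1$, so $Z$ is the projectivization of a rank $2$ bundle of quadratic forms vanishing on $S$.

\emph{Step 2: the equations.} Fix a closed point of $\PP^1$, with local ring $\mathfrak o$, uniformizer $\varpi$ and residue field $\kappa$. Put $m_0=1$ if its fiber lies in $\Delta_Z$, and $m_0=0$ otherwise. Choose a local basis $f_1,f_2$ of the rank $2$ bundle such that, in this fiber, $f_1$ is not on the horizontal part of $\Delta_Z$. In terms of bilinear forms, $f_2(x,y)=f_1(Tx,y)$, where the characteristic polynomial of $T$ has coefficients in $\mathfrak o$. Rescale both forms so that $\ord\det f_1\equiv m_0\pmod 2$. We need a lattice on which both forms are integral and $\ord\det f_1=m_0$.

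Let $\Lambda$ be maximal among the $T$-stable lattices on which $f_1$ is integral. Then the $\mathfrak o[T]$-module $M=\Lambda^\vee/\Lambda$ has no nonzero totally isotropic submodule. If $I$ is an ideal with $I^2M=0$, then $IM$ is totally isotropic. Hence $M$ is semisimple, and in particular $\varpi M=0$. Put $m=\dim_\kappa M=\ord\det f_1$.

At the generic point of the fiber $\lambda-T$ is invertible. So there
\[
\lambda f_1-f_2\cong f'\perp\varpi f'',
\]
where $f'$ and $f''$ are unimodular of ranks $5-m$ and $m$. The reduction of $f''$ is the pencil of forms $\varpi(\lambda f_1-f_2)$ on $M$. Since $S$ has a point, one of the reductions $\bar f'$, $\bar f''$ is isotropic over $\kappa(\lambda)$. If $\bar f''$ is isotropic, then $\varpi f_1$ and $\varpi f_2$ have a common nontrivial zero $x\in M$, by the Amer--Brumer theorem \cite{Br}.

Let $m_0=1$. Then $\bar f'$ has nontrivial discriminant, so $m\ne5$. If $m=3$, the binary form $\bar f'$ is anisotropic, so $x$ exists. Both forms are integral on $\Lambda+\mathfrak ox$, and on this lattice $\ord\det f_1=1$.

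Let $m_0=0$, and suppose that $m$ is $2$ or $4$. The discriminant of $\bar f''$ is trivial. So the characteristic polynomial of $T$ on $M$ is a square, and its minimal polynomial has degree at most $2$. The form $\bar f''$ is isotropic: for $m=2$ because of its discriminant, and for $m=4$ because $\bar f'$ has rank $1$. Then $x$ and $Tx$ span a totally isotropic submodule, a contradiction. Thus $m=0$.

At almost all points we can keep one fixed lattice and scaling. The local data glue to vector bundles on $\PP^1$, which split. This gives a model with $D=\Delta_Z$.
\end{proof}

\begin{lemma}\label{lem:types}
A minimal model with $e+3n\le3$ has constant coefficients or is of one of the types $T_1,\dots,T_5$. If $k=\kb$, then every minimal model with $\chi\ge-8$ is of one of these five types.
\end{lemma}

\begin{proof}
The quintic has distinct roots, so $e+n\ge0$. If $n=1$ and $e=-1$, then $\sigma$ is a connected component of $\Delta_Z$, contrary to Lemma~\ref{lem:parity}. So either $n=0$ and $e\le3$, or $n=1$ and $e=0$.

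All $e_i$ have the parity of $e$. The coefficients of $x_ix_j$ in $f_1$ and $f_2$ have degrees $\frac12(e_i+e_j)$ and $\frac12(e_i+e_j)+n$. Since $S$ does not contain the line $x_1=x_2=x_3=0$, we have $e_4\ge0$. If $e_5\ge0$, we get the constant model, $T_1$ or $T_3$.

If $e_5<0$, then $(0:0:0:0:1)\in S$. Nonsingularity at this point requires $e_1+e_5\ge0$ and $e_2+e_5+2n\ge0$. For $n=0$ this leaves $T_4$ and $T_5$. For $n=1$ it leaves $T_2$.

Now let $k=\kb$ and $\chi\ge-8$, that is, $2e+5n\le6$. If $\sigma\not\subset D$, then $e\ge0$. If $\sigma\subset D$, then the cover of $\sigma$ has at least two branch points, so $e+n=(D-\sigma)\cdot\sigma\ge2$. In both cases $e+3n\le3$. The constant model is excluded by $\rho(S)=1$.
\end{proof}

\begin{lemma}\label{lem:const}
If $S_0$ is a del Pezzo surface of degree $4$ over $k$ with $\rho(S_0)=1$, then $S_0\times\PP^1$ is irrational.
\end{lemma}

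\begin{proof}
Suppose the contrary. We may assume that $k\subset\CC$. The $k$-points are dense in $S_0$. Blowing up a general one gives a cubic surface $S_1$ of Picard rank $2$, with a conic bundle that has five degenerate fibers. On $Y=S_1\times\PP^1$, let $f$, $h$ and $y$ be the pull-backs of a conic, of $-K_{S_1}$ and of a point of $\PP^1$.

Write the monomial of $\beta$ as $Q^{f\cdot\beta}q^{h\cdot\beta}z^{2y\cdot\beta}$. Since $Y$ is Fano, the structure constants lie in $R_0[[Q]]$, where $R_0=\CC(q,z)[[\tau]]$. At $Q=\tau=0$, the product formula and the count used for \eqref{eq:hh} give
\[
f\star f=0,\qquad y\star y=z^2,\qquad h\star h=\tfrac32hf+5qf+4q^2.
\]
There is a factor of rank $2$ on which $y=z$ and $h=-2q-\frac12f$. Lift it to $R_0$. On this factor $\Eu=u_0+af$, where $a\in R_0$ has constant term $-\frac12$. The derivation $\partial_{af}$ multiplies $R_0Q^d$ by $ad$, which is not a positive integer. By Lemma~\ref{lem:nonsplit}, $m(Y)$ has an element that is at least $2$. Since $b_3(Y)=0$, this contradicts Corollary~\ref{cor:obstruction}.
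\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:list} and~\ref{thm:main}(1)]
If $X$ is rational, then $H^0(\GG)=0$ by Theorem~\ref{thm:conic}. By Proposition~\ref{prop:min} and \eqref{eq:adj}, a minimal model has $e+3n\le3$. It remains to apply Lemmas~\ref{lem:types} and~\ref{lem:const}.
\end{proof}

\subsection{The five types}\label{sec:five}
We describe the models of the five types, assuming that $\rho(S_{\kb(t)})=1$. Then $S$ contains no line over $\kb(t)$, and is irrational over this field \cite{Is}.

\emph{Type $T_1$.} The form $f_1$ is constant and $f_2$ is linear in $t_0,t_1$. So $X$ is birational to the quadric $f_1=0$.

\emph{Type $T_2$.} Put $y=(y_0,\dots,y_4)=(t_0x_1,t_1x_1,x_2,x_3,x_4)$. The equations are
\[
x_1x_5=A(y),\qquad x_5l(y)+t_0B_0(y)+t_1B_1(y)=0,
\]
where $l$ is linear and $A,B_0,B_1$ are quadratic. The open set $x_1\ne0$ is isomorphic to the complement of the plane $\Pi=\{y_0=y_1=0\}$ in the cubic
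\begin{equation}\label{eq:V}
V=\{Al+y_0B_0+y_1B_1=0\}\subset\PP^4.
\end{equation}

\emph{Type $T_3$.} The equations are quadratic forms in $t_0x_1,t_1x_1,x_2,\dots,x_5$. So the model is the total space of a pencil of hyperplane sections of an intersection of two quadrics $V_4\subset\PP^5$.

\emph{Type $T_4$.} After a linear change of $x_1,x_2$, the equations are $x_1x_5=A_1$ and $x_2x_5=A_2$, where $A_1,A_2$ do not involve $x_5$. So $X$ is birational to
\begin{equation}\label{eq:W}
W=\{x_2A_1=x_1A_2\}\longrightarrow\PP^1_{(x_1:x_2)}.
\end{equation}
We regard $W$ as a quadric surface bundle with fiber coordinates $x_3,x_4,t_0,t_1$. It is given by an $\OO(1)$-valued quadratic form on $\OO^2\oplus\OO(-1)^2$, whose discriminant has degree $8$.

\emph{Type $T_5$.} The equations are $x_5l_j+t_0A_j+t_1B_j=0$ for $j=1,2$, where $l_j,A_j,B_j$ are forms in $x_1,\dots,x_4$. Eliminating $x_5$ maps $S$ birationally onto the cubic surface
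\[
t_0(l_2A_1-l_1A_2)+t_1(l_2B_1-l_1B_2)=0.
\]
This surface varies with $t$, since $S$ is irrational over $\kb(t)$. Hence $X$ is birational to $\PP^3$ over $k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The conditions are necessary by part (1) and \cite{CG}. Conversely, let $\chi(S)\in\{0,-4,-8\}$. By Lemma~\ref{lem:types}, a minimal model is of one of the five types. Types $T_1$ and $T_5$ are rational.

For $T_3$ and $T_4$ we have $Z=\PP^1\times\PP^1$ and $e=2$. The second projection makes $k(X)$ the function field of a conic bundle over $\PP^1_{k(\lambda)}$ with two degenerate fibers. This surface has a point, so it is rational over $k(\lambda)$ \cite{Is}.

For $T_2$ the cubic $V$ is rationally connected, so it is not a cone over an elliptic curve. Hence $V$ is rational if it is singular.
\end{proof}

\begin{example}\label{ex}
Let $k=\mathbb Q$. Take quadratic forms $q_1,q_2$ in $x_0,\dots,x_3$ and $r_1,r_2$ in $z_0,z_1$. Let them be general subject to the following condition: the curve $q_1=q_2=0$ has a rational point, but has none on the plane $x_0=0$. Define $S\subset\PP^4_{k(t)}$ by
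\[
q_j(tz_0,x_1,x_2,x_3)+t\,r_j(z_0,z_1)=0,\qquad j=1,2.
\]
Putting $x_0=tz_0$ shows that $X$ is birational to $\{q_1r_2=q_2r_1\}\subset\PP^3\times\PP^1$. This quadric bundle has a section, so $X$ is rational.

For a solution in $k[[t]]$, reduction modulo $t$ shows that $t$ divides $x_1,x_2,x_3$, and then $z_0,z_1$. So $S$ has no $k(t)$-point.

The determinant of the pencil is $t^2(a_3c_2+ta_4c_1)$. Here $a_4$ and $c_2$ are the determinants of $\lambda q_1+\mu q_2$ and $\lambda r_1+\mu r_2$, and $a_3$ and $c_1$ are those of their restrictions to $x_0=0$ and $z_0=0$. Over $\kb$ the residues along $t=0$ and $t=\infty$ are $c_2$ and $a_4$. Their branch points lie on the irreducible curve $a_3c_2+ta_4c_1=0$, so this curve is ramified too. Thus $\rho(S_{\kb(t)})=1$, and the ramification curve over $\kb$ is nodal of bidegree $(5,3)$.

By Proposition~\ref{prop:min}, $\chi(S_{\kb(t)})=-8$. A model over $k$ with $\chi\ge-8$ would therefore be of type $T_5$, and would have a section. Hence $\chi(S)<-8$.
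\end{example}

\section{Proof of Theorem~\ref{thm:standard}}\label{sec:standard}

In this section $X$ is a standard fibration of degree $4$.

\begin{lemma}\label{lem:std}
The model $X$ is minimal, both over $\kb$ and over $k$.
\end{lemma}

\begin{proof}
It suffices to work over $\kb$. The family of quadrics $\lambda f_1+\mu f_2=0$ over $\FF_n$ is the blowup of the scroll along $X$, so it is nonsingular. Hence at each point of $D$ the two partial derivatives of the form have no common nontrivial zero on its kernel. So the corank is at most $2$.

At points of corank $1$ the curve $D$ is nonsingular. At points of corank $2$ it has nodes, where the cover is branched on both branches, as in Lemma~\ref{lem:model}. A fiber contained in $D$ meets the rest of $D$ in such nodes, so its residue is nontrivial. Thus $D=\Delta_Z$ is nodal, and Proposition~\ref{prop:min} applies.
\end{proof}

If $\chi(X)\notin\{0,-4,-8\}$, then $X_\kb$ is irrational. Otherwise $X$ is of one of the five types by Lemma~\ref{lem:types}. Type $T_5$ is rational by Section~\ref{sec:five}. We consider the other four.

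\subsection{Types $T_1$ and $T_3$}
For $T_1$ we have $e+n=1$, so $\sigma\not\subset D$ by the proof of Lemma~\ref{lem:types}. Thus the quadric $f_1=0$ is nonsingular. It is rational if and only if it has a point. By the Lang--Nishimura lemma this is equivalent to $X(k)\ne\varnothing$.

For $T_3$ the nonsingular variety $X$ is a Cartier divisor in $V_4\times\PP^1$ that maps onto $V_4$. So $V_4$ is nonsingular. A nonsingular intersection of two quadrics in $\PP^5$ is rational if and only if it contains a line \cite[Theorem~A]{BW}.

\subsection{Type $T_2$}
By \cite{CG}, it suffices to show that the cubic \eqref{eq:V} is nonsingular. A singular point $y$ lies in $\Pi$, satisfies $B_0=B_1=0$, and is singular on the plane cubic $Al=0$. The form $l|_\Pi$ is nonzero, since $S$ is nonsingular. So either $A(y)=l(y)=0$, or $y$ is a singular point of the conic $A|_\Pi=0$.

In the first case $S_{\kb(t)}$ contains the line through $(0:y_2:y_3:y_4:0)$ and $(0:0:0:0:1)$. In the second case $X$ contains the section $(0:y_2:y_3:y_4:0)$. Along it, $df_1$ is $dx_1$ times a linear form in $t_0,t_1$, so $X$ is singular. Both cases are impossible.

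\begin{remark}\label{rem:cubic}
Standard fibrations of type $T_2$ exist, so the rationality statement of \cite[Theorem~1.1]{Sh} holds only for its first family. Indeed, a general $X$ of type $T_2$ is nonsingular by \cite[Theorem~2.2]{Sh}. A general $V$ is nonsingular, since every cubic containing a line has the form \eqref{eq:V}. The divisor $x_1=0$ on $X$ is irreducible, so $\rho(X_\kb)=2$. Away from this divisor the fibers are hyperplane sections of $V$, and it cuts them in reduced curves. So the fibers have isolated singularities and are normal.

The two nodes found in \cite[Lemma~5.3]{Sh} lie on the blowup of $V$ along $V\cap\Pi$, over the two points where the conic meets the line. They are created by the blowup and do not come from singular points of $V$.
\end{remark}

\subsection{Type $T_4$}
The open subset $(t_0,t_1)\ne0$ of $W$ is isomorphic to an open subset of $X$. At a singular point of $W$ with $t_0=t_1=0$, the derivatives in $x_1,x_2$ show that $A_1$ and $A_2$ vanish at $(0,0,x_3,x_4)$. This would give a line on $S_{\kb(t)}$.

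So $W$ is nonsingular, and has eight degenerate fibers, all of rank $3$. Hence $\rho(W_\kb)=2$, and the intermediate Jacobian $J(W)$ has dimension $3$. The lines in the fibers form a surface $U$. It is a smooth conic bundle over the genus $3$ double cover $C\to\PP^1$ that parametrizes the rulings. Let $\iota$ be the involution of $C$.

If $W$ has a section, it is rational. For the converse we use the following result of \cite[Section~3]{BW}. Suppose that $W$ is rational and that $J(W)\cong\Pic^0_C$ as principally polarized abelian varieties over $k$. Then the codimension $2$ cycles in any Galois invariant class of algebraic equivalence form a torsor isomorphic to some $\Pic^d_C$. To our knowledge, the use of this obstruction to show that the Brauer class of a rational quadric surface bundle is constant is due to Wittenberg, cf.~\cite{CTP}. In our case a parity argument shows that the class vanishes.

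Let $I\colon\mathrm{CH}^2(W_\kb)\to\Pic(U_\kb)$ be the incidence correspondence. It sends a line in the ruling $c\in C$ of a nonsingular fiber to the fiber of $U$ over $\iota c$. So $I$ composed with its transpose is $-1$ on $\Pic^0_C$. Since $\dim J(W)=3$, the map $I$ is an isomorphism of principally polarized abelian varieties $J(W)\cong\Pic^0_U=\Pic^0_C$.

Let $s$ be a section of $W_\kb$, given by an isotropic line subbundle $\mathcal N$. It avoids the vertices of the degenerate fibers, and $I(s)$ is a section of $U_\kb$. We claim that $I(s)^2$ is odd.

Locally $W$ is given by $uv=\psi$, where $u$ is the coordinate on $\mathcal N$ and $\psi$ is the $\OO(1)$-valued binary form on $\mathcal N^\perp/\mathcal N$. Over $C$ we have $\psi=z\cdot\iota^*z$, where $z$ is a surjection onto a line bundle $\mathcal M$. So $\mathcal M\otimes\iota^*\mathcal M$ is the pull-back of $\OO(1)$, and $\deg\mathcal M=1$. The lines near $I(s)$ are
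\[
z=\varepsilon u,\qquad v=\varepsilon\,\iota^*z,
\]
and $I(s)$ is given by $\varepsilon=0$. Its normal bundle is therefore $\mathcal Hom(\mathcal N_C,\mathcal M)$, of degree $1-2\deg\mathcal N$. This proves the claim.

Suppose now that $W$ is rational. Algebraic and numerical equivalence of curves coincide on $W_\kb$, and both independent divisor classes are defined over $k$. So the class of $s$ is Galois invariant. By the result quoted above, the component of $\Pic_U$ containing $I(s)$ is isomorphic, as a torsor, to some $\Pic^d_C$.

Subtracting the pull-back of $\Pic^d_C$, we get a component with a $k$-point. This point is a Galois invariant class $\mathcal L\in\Pic(U_\kb)$ of degree $1$ on the fibers, with $\mathcal L^2$ odd. Its obstruction to descent in $\mathrm{Br}(k)$ is killed by each $h^i(\mathcal L)$. Hence it is killed by the odd number $\chi(U_\kb,\mathcal L)=\mathcal L^2-4$.

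So an odd multiple of $\mathcal L$ is defined over $k$. The generic fiber of $U\to C$ then has a divisor of odd degree, and thus a point. Hence the generic fiber of $W$ has a point over $k(C)$. A quadratic form of rank $4$ that is isotropic over its discriminant extension is isotropic. Therefore $W$ has a section over $k$. This proves Theorem~\ref{thm:standard}. \qed

\end{document}
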